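\documentclass[preprint,11pt,numbers]{elsarticle}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,top=26mm,bottom=26mm,left=27mm,right=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\biboptions{sort&compress}
\numberwithin{equation}{section}
\makeatletter
\let\ps@pprintTitle\ps@plain
\makeatother

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
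\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{frontmatter}

\title{The generalized Chen's conjecture for surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a biharmonic surface in a complete real analytic manifold
of bounded nonpositive sectional curvature is minimal. The codimension
is arbitrary, and the surface need not be complete. This settles the
generalized Chen's conjecture for surfaces in hyperbolic spaces and in
all symmetric spaces of noncompact type. More generally, an upper bound
$\kappa\geq0$ for the sectional curvature gives the sharp estimate
$|H|^2\leq\kappa$. In particular, every biharmonic surface in a unit
sphere satisfies $|H|\leq1$.
\end{abstract}

\end{frontmatter}

\section{Introduction}

A map $\varphi\colon M\to N$ between Riemannian manifolds is called
biharmonic if the bienergy
\[
 E_2(\varphi)=\frac12\int|\trace\nabla\mathrm d\varphi|^2\,\mathrm dv
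\]
is stationary under compactly supported variations~\cite{Jiang1986}.
For an isometric immersion the integrand is a constant multiple of
$|H|^2$, where $H$ is the mean curvature vector field. Minimal
submanifolds are therefore biharmonic, and the central question is
whether there are others when the ambient curvature is nonpositive.
B.-Y. Chen~\cite{Chen1991} predicted the answer in the flat case.

\medskip
\noindent\textbf{Chen's conjecture.}
\textit{The only biharmonic submanifolds of $\R^n$ are the minimal ones.}
\medskip

Chen and Jiang proved this for surfaces in $\R^3$
\cite{Chen1991,Jiang1987}. After the work on low dimensions
in~\cite{HV1995,FHZ2021,FHZ2023}, the case of hypersurfaces was completed
by Abraham~\cite{Abraham2026} and by Fu, Hong and Yang~\cite{FHY2026a}.
Caddeo, Montaldo and Oniciuc~\cite{CMO2001} extended the problem to
curved ambient spaces.

\medskip
\noindent\textbf{Generalized Chen's conjecture.}
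\textit{The only biharmonic submanifolds of a manifold of nonpositive
sectional curvature are the minimal ones.}
\medskip

Ou and Tang~\cite{OuTang2012} found counterexamples in incomplete
conformally flat manifolds, so some hypothesis on the ambient space is
needed. The principal open case is that of hyperbolic space. There the
conjecture holds for surfaces in $\mathbb H^3$~\cite{CMO2002} and for
all hypersurfaces~\cite{FHY2026a}. In any codimension, minimality follows
from global hypotheses on the submanifold, such as
properness~\cite{AM2013,Maeta2014} or completeness together with
$H\in L^2$~\cite{NU2013}.

Without global hypotheses, the results in higher codimension require
additional geometric structure, even for surfaces.
Maeta treated simple rotational surfaces in $\R^4$~\cite{MaetaRot2026}
and Wintgen ideal surfaces of codimension two~\cite{MaetaWintgen2026}.
Fu, Hong and Yang~\cite{FHY2026b} treated submanifolds with parallel
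normalized mean curvature vector field in nonpositive space forms, and
surfaces with flat normal bundle in $\R^4$ and $\mathbb H^4$. Their
argument for surfaces depends on the normal bundle having rank two.

Our first theorem removes, for surfaces, the conditions on the normal
bundle and on the codimension, and it does not require the ambient
curvature to be constant.

\begin{theorem}\label{thm:main}
Let $N^n$ be a complete real analytic Riemannian manifold whose
sectional curvature is bounded and nonpositive. Then every biharmonic
surface in $N^n$ is minimal.
\end{theorem}

The theorem applies to $\mathbb H^n$ for every $n$, to complex and
quaternionic hyperbolic spaces, to all other homogeneous spaces of
nonpositive curvature, and to compact analytic manifolds of nonpositive
curvature. It is a special case of the following a priori estimate.

\begin{theorem}\label{thm:bound}
Let $N^n$ be a real analytic Riemannian manifold.
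\begin{enumerate}
\item[\rm(i)] For each compact set $N_0\subset N$ there is a constant
$C$ such that every biharmonic surface $\varphi\colon M^2\to N$
satisfies $|H|\leq C$ on $\varphi^{-1}(N_0)$.
\item[\rm(ii)] If $N$ is complete and its sectional curvature is bounded
and at most $\kappa$, where $\kappa\geq0$, then every biharmonic surface
in $N$ satisfies $|H|^2\leq\kappa$.
\end{enumerate}
\end{theorem}

In the unit sphere, Oniciuc proved that $|H|\leq1$ when $|H|$ is
constant, and characterized equality; see~\cite{BMO2008}. Constancy of
$|H|$ is conjectured in~\cite{BMO2008}, and was recently proved for
surfaces with flat normal bundle in $\mathbb S^4$~\cite{AMOS2026}.
For surfaces, Oniciuc's conclusion holds without this hypothesis.

\begin{corollary}\label{cor:sphere}
A connected biharmonic surface in $\mathbb S^n$ satisfies $|H|\leq1$.
If equality holds at one point, then the surface is minimal in a
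hypersphere of radius $1/\sqrt2$.
\end{corollary}

\begin{remark}
The estimates hold for arbitrarily small pieces of surfaces, and the
constants do not depend on the distance to the boundary. Our proof uses
the two complex characteristics of the Laplacian on a surface. It does
not decide the conjectures for submanifolds of dimension at least three.
\end{remark}

Where $|H|^2>\kappa$, the function $|H|^2$ is strictly subharmonic. The
difficulty is that a local surface may end before a maximum is reached.
In~\cite{Abraham2026,FHY2026a,FHY2026b} this is overcome by reducing the
problem to ordinary differential equations and continuing their
solutions. We obtain a continuation principle without any such
geometric reduction. The complexified solution is a universal series in
the iterated integrals of its values on two characteristics. The
condition that $H$ is normal then defines an analytic subset of a
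Hilbert ball whose size is independent of the solution. Moving in this
set, we replace a given germ by another one at a definite distance.
This gives a maximum principle for the family of all germs, and reduces
part~(ii) of Theorem~\ref{thm:bound} to part~(i).

If (i) fails, we rescale at points where $|H|$ is large. The limit could
degenerate, with $H$ varying while $\varphi$ stays constant. We exclude
this by comparing three distant members of a sequence of continuations.
The limit is then a nontrivial solution of a Euclidean system, which
contains the equations of a biharmonic surface in $\R^n$. We show that
for a suitable solution of this system $\varphi_z$ is a finite sum of
products of holomorphic and antiholomorphic functions, and a comparison
of leading terms gives a contradiction.

Several tools come from other subjects. Treating $z$ and $\bar z$ as
independent variables in order to continue an analytic object goes back
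to Calabi~\cite{Calabi1953}, and our analytic set is analogous to the
one used by Diederich and Forn\ae ss~\cite{DF1978}. Series indexed by
trees are those of Butcher~\cite{Butcher1972} and
Gubinelli~\cite{Gubinelli2010}. The cutoff in the maximum principle is
of Cheng--Yau type, as in~\cite{AM2013,Maeta2014}.

Section~\ref{sec:prelim} contains the equations and two lemmas on
series. Continuation and the maximum principle are treated in
Section~\ref{sec:cont}, and rescaling in Section~\ref{sec:blow}.
Section~\ref{sec:euclid} is devoted to the Euclidean system, and
Section~\ref{sec:proof} completes the proofs.

\section{Preliminaries}\label{sec:prelim}

Let $N^n$ be real analytic. We write $D$ for the pull-back of the
Levi--Civita connection, put
$R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, and extend tensors complex
multilinearly. The symbol $|\cdot|$ denotes a Hermitian norm, and a dot
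denotes the standard bilinear form of $\C^n$. An isometric immersion is
biharmonic if and only if~\cite{Jiang1986}
\[
 \trace\bigl(D^2H+R(H,\mathrm d\varphi)\mathrm d\varphi\bigr)=0.
\]
On a surface, choose a conformal coordinate $z$ and put
\[
 w=\bar z,\qquad X=\varphi_z,\qquad Y=\varphi_w,\qquad
 \lambda=\ip XY,\qquad \tau=\ip HH.
\]
The biharmonic equation reads $D_zD_wH+D_wD_zH=R(X,H)Y+R(Y,H)X$.
Together with $[D_z,D_w]H=R(X,Y)H$ and the Bianchi identity, it gives
\begin{equation}\label{eq:system}
 D_wX=D_zY=\lambda H,\qquad D_zD_wH=R(X,H)Y,\qquad
 \ip XH=\ip YH=0.
\end{equation}
In analytic coordinates, the differential equations
in~\eqref{eq:system} take the form
\begin{equation}\label{eq:B}
 u_{zw}=B(u)(u_z,u_w),\qquad u=(\varphi,H),
\end{equation}
where $B(u)$ is real, symmetric and bilinear, and depends analytically
on $u$. Hence smooth solutions are real analytic~\cite{Morrey1958}, and
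they extend holomorphically to independent values of $z$ and $w$.

From now on, a \emph{solution} is a germ
$u=(\varphi,H)\colon(\C,0)\to TN$ satisfying~\eqref{eq:system}. We do
not require $\varphi$ to be conformal. The solution is \emph{proper} if
$X(0)\neq0$ and $H(0)\neq0$. Differentiating $\ip YH=0$ gives
$\ip Y{D_zH}=-\lambda\tau$. Therefore, if the sectional curvature is at
most $\kappa$, every solution satisfies
\begin{equation}\label{eq:subharmonic}
 |D_zH|^2\geq\lambda\tau^2,\qquad
 \tau_{zw}\geq2|D_zH|^2-2\kappa\lambda\tau.
\end{equation}

We next introduce the series. Put $d=2n$. A \emph{forest} $\omega$ is a
finite, possibly empty, multiset of trees, and a \emph{tree} is a pair
$[\omega]_i$ formed by a forest and an index $1\leq i\leq d$. The size
$|\omega|$ is additive and satisfies $|[\omega]_i|=|\omega|+1$. The
number of trees in $\omega$ is denoted by $\#\omega$. We regard trees as
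commuting variables and forests as monomials, and put
$x^i=[\varnothing]_i$. Define derivations and linear integration
operators by
\[
 \partial_i[\omega]_j=\delta_{ij}\omega,\qquad
 \int\omega\,\mathrm dx^i=[\omega]_i,\qquad
 \int a\,\mathrm db=\sum_i\int a\,\partial_ib\,\mathrm dx^i.
\]
Let $\A$ be the Banach algebra of series $a=\sum c_\omega\omega$ with
\[
 \|a\|=\sum_\omega|c_\omega|(1+\#\omega)2^{|\omega|}<\infty.
\]
Since $\int\omega\,\mathrm d\omega'$ is a sum of $\#\omega'$ trees of
size $|\omega|+|\omega'|$, we have
\begin{equation}\label{eq:integral}
 \Bigl\|\int a\,\mathrm db\Bigr\|\leq2\|a\|\,\|b\|.
\end{equation}
We write $\A(\mathcal E)$ for the series with coefficients in a Banach
space $\mathcal E$. If a map is holomorphic and bounded by $\Lambda$ on
the unit ball about $a_0\in\mathcal E$, then its Taylor series can be
evaluated at any $a\in\A(\mathcal E)$ with $\|a-a_0\|\leq1/6$. By the
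Cauchy estimates and polarization, the result is bounded and Lipschitz
in $a$, with constants $C\Lambda$. We also use the larger algebra $\A^+$
of series with $\sum|c_\omega|r^{|\omega|}<\infty$ for some $r>1$. It is
stable under each~$\partial_i$.

Let $\B$ be the open unit ball of the complex Hilbert space $\ell^2$
indexed by trees, and let $\B'=\{\|p\|\leq1/2\}$. Elements of $\A^+$ are
bounded holomorphic functions on $\B$, and they are weakly continuous on
the weakly compact set $\B'$. We have
\begin{equation}\label{eq:forests}
 \sum_\omega|\omega(p)|^2
 =\prod_{\text{trees }\theta}(1-|p_\theta|^2)^{-1}
 \leq(1-\|p\|^2)^{-1}.
\end{equation}
Thus $\partial_1,\ldots,\partial_d$ are mutually orthogonal holomorphic
vector fields on $\B$, with squared length given by the left-hand side
of~\eqref{eq:forests}. A holomorphic curve $p(z)$ in $\B$ is
\emph{horizontal} if it is tangent to their span. We then write $x'$ for
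the derivative of $x(p(z))\in\C^d$. Along a horizontal curve,
$\int a\,\mathrm db$ is a primitive of $a\,\mathrm db$. Every holomorphic
germ $(\C,0)\to(\C^d,0)$ has a unique horizontal lift through~$0$.

The \emph{ideal} of a set in $\B$ consists of the elements of $\A^+$
vanishing on it. The \emph{hull} of the set is the zero set of its ideal
in $\B$.

\begin{lemma}\label{lem:cramer}
Let $I$ be the ideal of a set $Z_0\subset\B$, and put
\[
 \mathcal D_p=\Bigl\{\xi\in\C^d:
 \sum_i\xi^i\partial_ia(p)=0\text{ for all }a\in I\Bigr\}.
\]
Suppose that $\dim\mathcal D_p$ attains its minimum over $Z_0$ at $p_0$,
and let $\xi\in\mathcal D_{p_0}$. Then there is $v\in(\A^+)^d$ with
$v(p_0)=\xi$ such that the complex integral curve of
$\sum v^i\partial_i$ through $p_0$ lies in the hull of $Z_0$.
\end{lemma}

\begin{proof}
Put $r=d-\dim\mathcal D_{p_0}$. After reordering the indices, choose
$a_1,\ldots,a_r\in I$ with $\det(\partial_ia_j)_{i,j\leq r}\neq0$ at
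$p_0$. For $m>r$, the Jacobian determinant of $a_1,\ldots,a_r,a$ with
respect to $\partial_1,\ldots,\partial_r,\partial_m$ has the form
$\sum_iv_m^i\partial_ia$. If $a\in I$, it vanishes on $Z_0$, by the
choice of $p_0$. Hence the derivations $\sum_iv_m^i\partial_i$ preserve
$I$, and the vectors $v_m(p_0)$ form a basis of $\mathcal D_{p_0}$. Take
the constant linear combination $v$ with $v(p_0)=\xi$. Along its
integral curve, every $a\in I$ vanishes to infinite order at $p_0$.
\end{proof}

Let $v\in(\A^+)^d$, $\|p_0\|\leq1/4$ and $v(p_0)\neq0$. Continue the
integral curve through $p_0$ along a Brownian path in the plane of
complex time. This gives a process $p_s$, defined up to the first time
$T$ at which $\|p_s\|=1/2$. For a function $\chi$ which is bounded,
smooth and subharmonic along the curve, It\^o's formula gives
\begin{equation}\label{eq:ito}
 \E\,\chi(p_T)-\chi(p_0)=2\,\E\int_0^T\chi_{z\bar z}\,\mathrm ds,
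\end{equation}
once we know that $T$ is finite.

\begin{lemma}\label{lem:exit}
Almost surely $T<\infty$. Moreover, $\E|x(p_T)-x(p_0)|^2\geq1/8$.
\end{lemma}

\begin{proof}
Since $x$ is bounded and $x'=v$, It\^o's formula at finite times gives
$\E\int_0^T|v(p_s)|^2\,\mathrm ds<\infty$. Choose $i$ with
$v^i(p_0)\neq0$. The bounded conformal martingale $v^i(p_{s\wedge T})$
converges, and on $\{T=\infty\}$ its limit must be zero. It is a time
change of a planar Brownian motion, which almost surely avoids
zero~\cite[Chapter~V]{RY1999}. Thus $T<\infty$.
By~\eqref{eq:forests}, $\|p'\|^2\leq\frac43|x'|^2$ on $\B'$. Applying
\eqref{eq:ito} to $\|p\|^2$ and to $|x-x(p_0)|^2$, we obtain the lower
bound $\frac34(\frac14-\frac1{16})>\frac18$.
\end{proof}

\section{Continuation of local solutions}\label{sec:cont}

Let $u$ be a proper solution. Choose analytic coordinates near
$\varphi(0)$, affine ones if $N=\R^n$. Rescale the coordinates of
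$\varphi$ and of $H$ by two positive constants, so that the metric and
$B$ are holomorphic and bounded on the complex unit ball about $u(0)$,
with $|B|\leq\Lambda$. We write $x=(x^\varphi,x^H)\in\C^n\times\C^n$.

Elements of $\A(\A)$ are functions on $\B\times\B$, and a tilde will
refer to the second factor. If $\delta>0$ is small in terms of $n$ and
$\Lambda$, then~\eqref{eq:integral} and the contraction principle give a
unique solution $U\in\A(\A)^d$, close to $u(0)$, of
\begin{equation}\label{eq:U}
 U=u(0)+\delta x+\delta\tilde x
   +\iint B(U)(\mathrm dU,\tilde{\mathrm d}U).
\end{equation}
The last term has norm at most $C(n)\Lambda\delta^2$, and $U$ depends
continuously on $B$ and $u(0)$. We have $U(p,0)=u(0)+\delta x(p)$, and
uniqueness gives $\overline{U(p,\bar q)}=U(q,\bar p)$.

For a curve $p$, write $\bar p(w)=\overline{p(\bar w)}$. If $p$ and $q$
are horizontal, then $U(p(z),\bar q(w))$ satisfies~\eqref{eq:B}, and
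\begin{equation}\label{eq:velocity}
 u_z=\delta\bigl(x'+O(\Lambda\delta)|x'|\bigr),\qquad
 X=\delta\bigl((x^\varphi)'+O(\Lambda\delta)|(x^\varphi)'|\bigr).
\end{equation}
For the second formula, note that the equation for $\varphi_{zw}$
contains no derivative of $H$. Hence, for $i>n$, the series
$\partial_iU^\varphi(p,\cdot)$ is a fixed point of a linear contraction,
and so it vanishes. We take $\delta$ so small that the relative errors
in~\eqref{eq:velocity} are less than $1/2$.

Let $\gamma$ be the horizontal lift of $(u(z,0)-u(0))/\delta$, defined
on a small disc. A holomorphic solution of~\eqref{eq:B} is determined by
its values on the two axes, so
\[
 u(z,w)=U(\gamma(z),\bar\gamma(w)).
\]
We denote by $I$ and $Z$ the ideal and the hull of the image of
$\gamma$. Put
\[
 \Theta=\int\ip{U^H}{\mathrm dU^\varphi}\in\A(\A),
\]
where the metric is evaluated at $U^\varphi$.

\begin{lemma}\label{lem:hull}
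Suppose that $\Theta(p,\bar q)=0$ for all $p,q$ in a set $Z_0$. If $p$
and $q$ are horizontal curves in the hull of $Z_0$, then
$U(p(z),\bar q(w))$ satisfies~\eqref{eq:system}. This applies in
particular to horizontal curves in $Z$.
\end{lemma}

\begin{proof}
For $q\in Z_0$, the series $\Theta(\cdot,\bar q)$ belongs to the ideal
of $Z_0$, and so it vanishes on the hull. Repeating the argument in the
second variable, we see that $\Theta(p,\bar q)=0$ for all $p,q$ in the
hull. Differentiation gives $\ip XH=0$. Interchanging the curves and
conjugating gives $\ip YH=0$. Finally,
$\Theta(\gamma(z),\bar\gamma(w))=\int_0^z\ip XH\,\mathrm dz=0$.
\end{proof}

A \emph{continuation} of $u$ is a proper solution of the form
$U(p(z),\bar p(w))$, where $p$ is a horizontal germ in $Z$. It need not
be an analytic continuation of $u$ in the usual sense. A family of
proper solutions is \emph{stable} if it contains all continuations of
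its members, for all the choices made above.

The dimension of $\mathcal D_p$ is minimal on $\gamma$ outside a
discrete set, and $\mathcal D_p$ contains the tangent $x'$ of $\gamma$.
Apply Lemma~\ref{lem:cramer} to this tangent, at a point $p_0$ with
$\|p_0\|\leq1/4$ and $(x^\varphi)'\neq0$. We call the resulting integral
curve an \emph{orbit}. The point $p_0$ can be taken arbitrarily close to
$0$. By~\eqref{eq:velocity}, the solutions along an orbit have $X\neq0$
outside a discrete set. For an orbit, put
\[
 Q_\varphi=\E|x^\varphi(p_T)-x^\varphi(p_0)|^2,\qquad
 Q_H=\E|x^H(p_T)-x^H(p_0)|^2.
\]
Lemma~\ref{lem:exit} gives
\begin{equation}\label{eq:Q}
 Q_\varphi+Q_H\geq\tfrac18.
\end{equation}

\begin{proposition}\label{prop:maximum}
Let $N$ and $\kappa$ be as in Theorem~\ref{thm:bound}{\rm(ii)}, and let
$\mathcal S$ be a stable family. Suppose that $|H(0)|$ is bounded on
$\mathcal S$ whenever $\varphi(0)$ is restricted to a compact set. Then
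$|H(0)|^2\leq\kappa$ on $\mathcal S$.
\end{proposition}

\begin{proof}
A complete manifold of bounded curvature carries a smooth proper
function $\rho\geq0$ with bounded gradient and
Hessian~\cite{Shi1997,Tam2010}. Suppose that $\tau(0)>a>\kappa$ for some
member of $\mathcal S$. On $\{\rho<r\}$ put
\[
 \psi=a(1-\rho/r)^{-2},\qquad \chi(\varphi,H)=|H|^2-\psi(\varphi).
\]
For $r\geq1$ we have $|\nabla\psi|\leq C\psi^{3/2}/r$ and
$|\Hess\psi|\leq C\psi^2/r$, with $C$ independent of $r$. Along a
solution,
$(\psi\circ\varphi)_{zw}=\Hess\psi(X,Y)+\lambda\,\mathrm d\psi(H)$.
Where $\chi>0$, inequality~\eqref{eq:subharmonic} therefore gives
\[
 \chi_{zw}\geq\Bigl(2-\frac{2\kappa}a-\frac Cr\Bigr)|D_zH|^2.
\]
Fix $r$ so large that the coefficient is positive and that the supremum
$\chi_*$ of $\chi(u(0))$ over $\mathcal S$ is positive. By hypothesis,
$\chi_*$ is finite, and there is a maximizing sequence for which $u(0)$
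converges to a point $u_*$ with $\chi(u_*)=\chi_*$. Since
$|D_zH|^2\geq a^2\lambda$ near $u_*$, all solutions satisfy
$\chi_{zw}\geq c|u_z|^2$ in a fixed neighborhood of $u_*$.

Use the same coordinates and the same $\delta$ for all late members of
the sequence, with $\delta$ so small that $U(p,\bar p)$ stays in this
neighborhood. For an orbit, \eqref{eq:ito}, \eqref{eq:velocity}
and~\eqref{eq:Q} give
\[
 \E\,\chi(U(p_T,\bar p_T))\geq\chi(U(p_0,\bar p_0))+c\delta^2/32.
\]
Taking $p_0$ close to $0$, we find a continuation with $\chi>\chi_*$.
This contradicts stability.
\end{proof}

\section{Solutions with large mean curvature}\label{sec:blow}

Fix $o\in N$ and coordinates in which the metric at $o$ is standard.
Let $\Gamma$ denote the Christoffel symbols. Consider a proper solution
with $\varphi(0)$ close to $o$ and $f=|H(0)|$ large. For a \emph{scale}
$\varepsilon\in\{1,\frac12,\frac14,\ldots\}$, put $\ell=\varepsilon/f$
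and use the rescaled coordinates
\[
 \bigl((\varphi-\varphi(0))/\ell,\ H/f\bigr).
\]
Every term of~\eqref{eq:B} which contains $\Gamma$, $\partial\Gamma$ or
$R$ then has a coefficient $O(\ell)$, whereas $\lambda H$ acquires the
factor $\varepsilon$. Hence
\begin{equation}\label{eq:rescaled}
 B=\varepsilon\bigl(B_0+o(1)\bigr)
 \qquad\text{as }\varphi(0)\to o,\ f\to\infty,
\end{equation}
uniformly in $\varepsilon$, where $B_0$ is the coefficient for $\R^n$.
We can therefore use one small number $\delta=\delta(n)\leq1/100$ in
Section~\ref{sec:cont}, with $\delta\|x\|\leq1/20$. In the rescaled
coordinates,
\begin{equation}\label{eq:almost}
 U=u(0)+\delta x+\delta\tilde x+O(\varepsilon).
\end{equation}
We call $\varepsilon$ \emph{active} if some orbit at this scale has
$Q_\varphi\geq1/16$.

\begin{proposition}\label{prop:limit}
Let $u_k$ be proper solutions with $\varphi_k(0)\to o$ and
$f_k\to\infty$, for which a fixed scale $\varepsilon$ is active. Then
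there is a proper solution in $\R^n$. After passing to a subsequence, it
can be chosen with
\[
 H=\lim_k\frac{H_k(0)}{f_k}+2\delta\operatorname{Re}x^H(p(z)),
\]
where the horizontal curve $p$ satisfies $a(p(z))=0$ whenever $a$ is a
limit in $\A$ of elements $a_k$ of the ideals $I_k$.
\end{proposition}

\begin{proof}
Pass to a subsequence along which $H_k(0)/f_k$ converges.
By~\eqref{eq:rescaled}, the series $U_k$ and $\Theta_k$, formed in the
rescaled coordinates, converge to the series $U$ and $\Theta$ of the
coefficient $\varepsilon B_0$. Using an orbit with $Q_\varphi\geq1/16$
for each $k$, define positive semidefinite matrices of measures on $\B'$
by
\[
 m_k^{ij}(\Omega)=2\,\E\int_0^T
 \mathbf 1_\Omega(p_s)\,(x^i)'\,\overline{(x^j)'}\,\mathrm ds.
\]
Their masses are bounded. Give $\B'$ the weak topology and assume that
$m_k\to m$. The measure $m^\varphi=\sum_{i\leq n}m^{ii}$ has mass at
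least $1/16$. Let $Z_0$ be its support. Each point of $Z_0$ is a weak
limit of points of the hulls $Z_k$. Hence $\Theta(p,\bar q)=0$ for
$p,q\in Z_0$, and the limits $a$ in the statement vanish on $Z_0$.

Let $a\in\A^+$ and $\eta>0$. Along an orbit, the function
$\chi=(\eta^2+|a|^2)^{1/2}$ satisfies
$\chi_{z\bar z}\geq|a'|^2/(4\chi)$. By~\eqref{eq:ito},
\[
 \int_{\{|a|<\eta\}}\sum_{i,j}\partial_ia\,
 \overline{\partial_ja}\,\mathrm dm_k^{ij}
 \leq6\eta\,(\eta+\sup|a|).
\]
The set $\{|a|<\eta\}$ is open, so the inequality passes to $m$. Let
$\eta\to0$. If $a$ vanishes on $Z_0$, it follows that $(\partial_ia)$
annihilates the columns of the density of $m$ with respect to its trace,
almost everywhere on $Z_0$. Since $\A^+$ is a countable union of
separable Banach spaces, the null set can be chosen independently of
$a$. Thus, for $m^\varphi$-almost every $p$, the space $\mathcal D_p$
associated with $Z_0$ contains a vector $\xi$ with $\xi^\varphi\neq0$.

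The set where $\dim\mathcal D_p$ is minimal is nonempty and open in
$Z_0$, so it contains such a point. Lemma~\ref{lem:cramer} gives a
horizontal curve $p$ in the hull of $Z_0$ with $(x^\varphi)'\neq0$. By
Lemma~\ref{lem:hull} and~\eqref{eq:velocity}, the pair
$(\varepsilon U^\varphi,U^H)(p(z),\bar p(w))$ is a proper solution in
$\R^n$. Since the $H$-component of $B_0$ vanishes, $H$ has the stated
form.
\end{proof}

\begin{proposition}\label{prop:active}
Let $\mathcal S$ be a stable family containing a sequence with
$\varphi(0)\to o$ and $f\to\infty$. Then it contains such a sequence for
which a fixed scale is active.
\end{proposition}

\begin{proof}
Suppose not. Constants denoted by $C$, or implicit in $O(\cdot)$, depend
only on $n$ and on the metric near $o$. We shall choose a small
$\sigma>0$, and then $\varepsilon_*\leq\sigma$ small in terms of
$\sigma$. If a member of $\mathcal S$ has $\varphi(0)$ close enough to
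$o$ and $f$ large enough, then all its active scales are less than
$\varepsilon_*/2$.

\smallskip\noindent\emph{Step 1. A sequence of continuations.}
For such a member, all sufficiently small scales are active. Indeed,
suppose that $\varphi^1_z(0)\neq0$. Then
$H(z,0)-H(0)=h(\varphi^1(z,0)-\varphi^1(0))$ for a holomorphic germ $h$.
For small $\ell$, the components of $x^H-h(\delta\ell x^1)/(\delta f)$
belong to $I$, and they force $|(x^H)'|\leq|(x^\varphi)'|$ on every
orbit. The assertion follows from~\eqref{eq:Q}.

Let $\varepsilon/2$ be the largest active scale. From now on we work at
the scale $\varepsilon$. Every orbit at this scale has $Q_H\geq1/16$.
Since $x^H(p_s)$ is a conformal martingale, \eqref{eq:almost} shows that
the expected value of $|H|^2/f^2$ at $U(p_T,\bar p_T)$ is at least
$1+\delta^2/16-C\varepsilon-C\|p_0\|$. Hence there is a continuation
whose value of $f$ is larger by at least the factor
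$q=(1+\delta^2/20)^{1/2}$.

We also claim that, with $c_0=1/(8\sqrt n)$, there are points
$y,y'\in Z\cap\B'$ and a unit vector $\xi$, equal to $(x^\varphi)'$ at a
point of a horizontal curve in $Z$, such that
\begin{equation}\label{eq:visible}
 \bigl|\xi\cdot\overline{(x^\varphi(y)-x^\varphi(y'))}\bigr|\geq c_0.
\end{equation}
Take an orbit with $Q_\varphi\geq1/16$ at the scale $\varepsilon/2$, and
put $\Delta=x^\varphi(p_T)-x^\varphi(p_0)$. The Hermitian matrix
\[
 \Sigma=\E(\Delta\otimes\bar\Delta)
 =2\,\E\int_0^T(x^\varphi)'\otimes\overline{(x^\varphi)'}\,\mathrm ds
\]
satisfies $\trace\Sigma^2\geq(\trace\Sigma)^2/n$. Consequently, some
normalized tangent $\xi$ satisfies
$\E|\xi\cdot\bar\Delta|^2\geq\trace\Sigma/n\geq1/(16n)$. Now divide each
tree coordinate by $2$ for every index $i\leq n$ occurring in the tree.
This map preserves horizontal curves, and it sends the curve $\gamma$
and its hull at the scale $\varepsilon/2$ into those at the scale
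$\varepsilon$. This proves~\eqref{eq:visible}.

Iterating, we obtain solutions
\[
 u_{l+1}(z,w)=U_l(p_l(z),\bar p_l(w)),\qquad
 f_{l+1}\geq qf_l,\qquad l\geq0,
\]
with associated data $\varepsilon_l\leq\varepsilon_*$, $\ell_l$,
$\gamma_l$, $I_l$, $Z_l$ and $\xi_l$. Here and below, $U_l$ is written in
the original coordinates. Put $p_l^*=p_l(0)$. The base point moves by at
most $\ell_l$ at the $l$th step, and $\sum\ell_l\leq C/f_0$. Thus, for a
suitable $u_0$, the construction never stops, and the metric differs
from the standard one by $O(\sigma)$ at all points used below. Define
\[
 G_l=\tfrac12H_0(0)+\delta\sum_{r<l}f_r\,\overline{x^H(p_r^*)}.
\]
By~\eqref{eq:almost},
\begin{equation}\label{eq:G}
 H_l(0)=G_l+\bar G_l+O(\sigma f_l),\qquad f_l/3\leq|G_l|\leq Cf_l.
\end{equation}

\smallskip\noindent\emph{Step 2. Choice of three indices.}
There are $i<j<k$ such that
\begin{equation}\label{eq:indices}
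 \sum_{l=i}^k\varepsilon_l\leq\sigma,\qquad
 f_j\geq\varepsilon_i^{-3}f_i,\qquad f_k\geq\varepsilon_j^{-3}f_j,
\end{equation}
and such that, for $l=i$ and $l=j$,
\begin{equation}\label{eq:directions}
 |\xi_l-\xi_k|\leq\frac{c_0}2,\qquad
 \Bigl|\frac{G_l}{|G_l|}-\frac{G_k}{|G_k|}\Bigr|\leq\frac1{16}.
\end{equation}
By compactness of the sphere, any $J=J(n)$ indices contain three
satisfying~\eqref{eq:directions}. It therefore suffices to find
$l_1<\cdots<l_J$ with $q^{l_{r+1}-l_r}\geq\varepsilon_{l_r}^{-3}$ and
$\sum_{l=l_1}^{l_J}\varepsilon_l\leq\sigma$. This is immediate if
$\sum\varepsilon_l<\infty$. Otherwise, take $J$ consecutive intervals of
integers on each of which the sum of the $\varepsilon_l$ lies between
$\sigma/(2J)$ and $\sigma/J$. An interval with last element $b$ contains
an $l$ with $q^{b-l}\geq\varepsilon_l^{-3}$, since otherwise its sum
would be at most
$\varepsilon_*^{1/2}\sum_{r\geq0}q^{-r/6}<\sigma/(2J)$. Choose one such
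$l$ in each interval.

\smallskip\noindent\emph{Step 3. Solutions joining distant germs.}
Let $\A_l$ be the algebra of germs $a(\bar\gamma_l(w))$, $a\in\A$, with
the quotient norm. Each $y\in Z_l$ defines a character
$a\mapsto a(\bar y)$ of $\A_l$, which we call the value at $y$.
Inequality~\eqref{eq:integral} holds in $\A_l$ for integration in $w$
from~$0$.

For $i<m\leq k$, a \emph{history} at stage $m$ is a family of
\emph{blocks} $(\varphi,H)\in\A_l^{2n}$, $i\leq l<m$, such that the value
of block $l$ at $p_l^*$ equals the value of block $l+1$ at $0$. Its
\emph{endpoint} is the value of the last block at $p_{m-1}^*$. On block
$l$, with $\mathrm d$ referring to $w$, put
\begin{equation}\label{eq:data}
 \Phi_l=\int\mathrm d\varphi,\qquad
 K_l=\int\bigl(\mathrm dH+\Gamma(\mathrm d\varphi,H)\bigr).
\end{equation}

We claim that there is a series
$h_m\in\A\bigl(\bigoplus_l\A_l^{2n}\bigr)$, whose values $h_m(p)$ are
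histories with endpoint $U_m(p,0)$, with two properties. First, for every
horizontal curve $p$ in $Z_m$, each block of $h_m(p(z))$
satisfies~\eqref{eq:system}. Second, for all $p\in\B$,
\begin{equation}\label{eq:history}
 \|\Phi_l/\ell_l-\delta x^\varphi\|+\|K_l/f_l-\delta x^H\|
 \leq C\sum_{r=l}^m\varepsilon_r,\qquad i\leq l<m.
\end{equation}

We argue by induction, starting with the empty history $h_i$. Appending
the block $U_{m-1}(p_{m-1}(z),\cdot)$ to $h_{m-1}(p_{m-1}(z))$ gives a
holomorphic family $\hat h(z)$ of histories at stage $m$, with endpoint
$u_m(z,0)$. By the induction hypothesis, Lemma~\ref{lem:hull}
and~\eqref{eq:almost}, it satisfies~\eqref{eq:system}, and it satisfies
\eqref{eq:history} with the sum stopped at $m-1$.

For any family of histories satisfying~\eqref{eq:system}, let $\mu$ be
the primitive of $\lambda\,\mathrm dw$ which matches at the junctions and
vanishes at the endpoint. Put $W=X-\mu H$, and let $X_*$ be the value of
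$X$ at the endpoint. Using $\ip YH=0$ and $R(H,H)=0$, we obtain
\begin{gather}
 \mathrm d\mu=\ip W{\mathrm d\varphi},\qquad
 \mathrm dW+\Gamma(\mathrm d\varphi,W)=-\mu\,\mathrm dK_l,
 \label{eq:muW}\\
 \begin{aligned}
 \partial_z\Phi_l&=\int\bigl(\ip W{\mathrm d\varphi}H
      -\Gamma(W+\mu H,\mathrm d\varphi)\bigr),\\
 \partial_zK_l&=\int\bigl(R(W,H)\mathrm d\varphi
      -\Gamma(W+\mu H,\mathrm dK_l)\bigr).
 \end{aligned}\label{eq:evolution}
\end{gather}
The purpose of this substitution is that the large vector $H$ does not
occur in~\eqref{eq:muW}.

Now take arbitrary data with $\|\Phi_l\|\leq2\ell_l$ and
$\|K_l\|\leq2f_l$, an endpoint in the rescaled unit ball about $u_m(0)$,
and a vector $X_*$. Put $L_l=\sum_{r=l}^m\ell_r$. Since
$f_{r+1}\geq qf_r$, the first inequality in~\eqref{eq:indices} gives
\[
 L_i\leq\sigma,\qquad \sum_{l=i}^mL_lf_l\leq C\sigma.
\]
Therefore~\eqref{eq:data} and~\eqref{eq:muW} can be solved backwards from
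the endpoint by contraction. They determine $\varphi,H,\mu,W$ uniquely
and holomorphically, and on block $l$,
\begin{equation}\label{eq:backward}
 \|H\|\leq Cf_m,\qquad \|W-X_*\|\leq C\sigma|X_*|,\qquad
 \|\mu\|\leq CL_l|X_*|.
\end{equation}
For $X_*=\delta\ell_m(x^\varphi)'$, both $\|W\|\,\|H\|$ and
$\|W+\mu H\|$ are at most $C\varepsilon_m|x'|$. The right-hand sides
of~\eqref{eq:evolution} are then bounded by $C\varepsilon_m\ell_l|x'|$
and $C\varepsilon_mf_l|x'|$, respectively.

Let $S=(\Phi_l/\ell_l,K_l/f_l)_l$, with the supremum norm over $l$. We
have shown that the data $S(z)$ of $\hat h(z)$ satisfy an equation
$S'=\mathcal V(S,\delta x)x'$ along $\gamma_m$, where $\mathcal V$ is
holomorphic and bounded by $C\varepsilon_m$ on the unit ball about
$(S(0),0)$. The constant does not depend on the number of blocks. The
equation
\[
 \mathbf S=S(0)+\int\mathcal V(\mathbf S,\delta x)\,\mathrm dx
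\]
has a series solution with $\|\mathbf S-S(0)\|\leq C\varepsilon_m$, and
$S(z)=\mathbf S(\gamma_m(z))$ by uniqueness. Let $h_m$ be the series of
histories with data $\mathbf S$ and endpoint $U_m(\cdot,0)$. It
satisfies~\eqref{eq:history}.

After integration in $w$ where necessary, each equation
of~\eqref{eq:system} for block $l$ of $h_m(p(z))$ has the form
$a(p(z))=0$, or the form $a(p(z))'=0$ with $a(0)=0$, for a series
$a\in\A(\A_l)$ independent of the horizontal curve $p$. The equations
hold for $p=\gamma_m$. Thus the composition of $a$ with any bounded
linear functional belongs to $I_m$, and $a$ vanishes on $Z_m$. This
proves the claim.

\smallskip\noindent\emph{Step 4. The contradiction.}
Evaluate $h_k$ along the curve in $Z_k$ which defines $\xi_k$, at the
corresponding point $p$, and rescale its parameter so that $X_*=\xi_k$.
By~\eqref{eq:system}, the quantity $\ip XX$ is constant along the
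history, and $\ip WW=\ip XX+\mu^2\tau$. Hence~\eqref{eq:backward} gives
\begin{equation}\label{eq:mutau}
 |\mu^2\tau|\leq C
\end{equation}
at every point of every block.

By \eqref{eq:G}, \eqref{eq:indices}, \eqref{eq:data}
and~\eqref{eq:history}, on the blocks $l\leq j$ we have, in norm,
\[
 H=\bar G_k+\delta f_kx^H(p)+O(\sigma f_k).
\]
Let $y_1\in Z_i$ and $y_2\in Z_j$. Integrating
$\mathrm d\tau=2\ip H{\mathrm dK_l}$ from $y_1$ to $y_2$, we obtain
\[
 \tau(y_2)-\tau(y_1)
 =2\bigl(\bar G_k+\delta f_kx^H(p)\bigr)\cdot
   \bigl(G_j+\delta f_j\overline{x^H(y_2)}\bigr)+O(\sigma f_jf_k).
\]
By~\eqref{eq:G} and~\eqref{eq:directions}, this has absolute value at
least $f_jf_k/9$ when $\sigma$ is small. It follows that, for $l=i$ or
for $l=j$, we have $|\tau|\geq f_lf_k/18$ on all of $Z_l$. For this $l$,
\eqref{eq:mutau} and~\eqref{eq:indices} give
\[
 |\mu|\leq C(f_lf_k)^{-1/2}\leq C\sigma^{1/2}\ell_l\qquad\text{on }Z_l.
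\]
On the other hand, let $y,y'\in Z_l$ be the points
in~\eqref{eq:visible}. Equations \eqref{eq:history}, \eqref{eq:muW}
and~\eqref{eq:backward} yield
\[
 \mu(y)-\mu(y')=\delta\ell_l\,\xi_k\cdot
 \overline{(x^\varphi(y)-x^\varphi(y'))}+O(\sigma\ell_l).
\]
By~\eqref{eq:visible} and~\eqref{eq:directions}, the first term has
absolute value at least $c_0\delta\ell_l/2$. This is impossible for small
$\sigma$.
\end{proof}

\section{The limit system in Euclidean space}\label{sec:euclid}

\begin{proposition}\label{prop:euclid}
There is no proper solution in $\R^n$.
\end{proposition}

For a proper solution in $\R^n$, we have $H=F(z)+G(w)$ with $G=\bar F$,
where $F$ is holomorphic and unique up to a constant in $i\R^n$. The
system becomes
\begin{equation}\label{eq:flat}
 X_w=Y_z=\lambda H,\qquad X\cdot H=Y\cdot H=0,\qquad X\cdot Y=\lambda.
\end{equation}
Differentiating $X\cdot H=0$, we obtain
\begin{equation}\label{eq:linear}
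 \lambda\tau=-G'\cdot X,\qquad X_w=-\frac{G'\cdot X}\tau\,H.
\end{equation}
The field $H$ cannot take values in a fixed line $\R b$, since then
$X\cdot b=0$ and $\lambda H\cdot b=0$. In particular, $F$ is not
constant. Let $V\subset\C^n$ be the Zariski closure of the image of $F$.
It is irreducible. Let $E$ be the span of the differences of its points.
The values of $G'$ span $\bar E$, so
\begin{equation}\label{eq:span}
 b\cdot G'\not\equiv0\qquad\text{for }b\in E\setminus\{0\}.
\end{equation}

\begin{lemma}\label{lem:cone}
If there is a proper solution in $\R^n$, then there is one for which $V$
is a complex cone with vertex $0$, or is invariant under the translations
in $\C b$ for some $b\in\R^n\setminus\{0\}$.
\end{lemma}

\begin{proof}
Choose a proper solution for which $m=\dim V$ is minimal. Let
$\mathcal S$ be the family of proper solutions for which $F$ can be
chosen with values in this variety $V$. For a member of $\mathcal S$, a
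polynomial vanishing on $V$ gives a polynomial in $x^H$ belonging to $I$.
Since $U^H$ is affine in $x^H$ and $\tilde x^H$, the family is stable. By
Propositions~\ref{prop:maximum} and~\ref{prop:active}, it contains a
sequence $u_k$ to which Proposition~\ref{prop:limit} applies. Write
$F_k(0)=\frac12H_k(0)+iy_k$.

Let $\mathcal G$ be the group of maps $\zeta\mapsto r\zeta+iy$ with $r>0$
and $y\in\R^n$, and put $g_k(\zeta)=(\zeta-iy_k)/f_k$. Let $J$ be the
space of polynomials of degree at most $\nu$ vanishing on $V$. We take
$\nu$ so large that the codimension of $J$, which is $O(\nu^m)$, is less
than $\binom{\nu+m+1}{m+1}$. The corresponding spaces $g_kJ$ for $g_kV$
converge, along a subsequence, to a point $J_\infty$ of the Grassmannian.
By the choice of $\nu$, the zero set $V_\infty$ of $J_\infty$ has
dimension at most $m$. For $P\in g_kJ$, the polynomial
$P(H_k(0)/(2f_k)+\delta x^H)$ belongs to $I_k$. Hence the solution given
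by Proposition~\ref{prop:limit} has a holomorphic part with values in
$V_\infty$. By minimality, its Zariski closure $V'$ is an irreducible
component of $V_\infty$.

The action of $\mathcal G$ is semialgebraic, so its orbits are locally
closed and have boundaries of smaller dimension. If
$J_\infty\notin\mathcal GJ$, the stabilizer of $J_\infty$ therefore has
positive dimension. If $J_\infty\in\mathcal GJ$, the stabilizer is
nontrivial, because $g_k$ diverges. It again has positive dimension,
because $\mathcal G$ has no torsion. A one-parameter subgroup of the
stabilizer preserves $V'$. It consists of translations in a line $i\R b$
or of dilations about a point of $i\R^n$, and we may move this point to
$0$. Since $V'$ is algebraic, it is invariant under the complexified
subgroup.
\end{proof}

We fix a solution as in Lemma~\ref{lem:cone}. Let $k_z$ and $k_w$ be the
fields of meromorphic germs in $z$ and in $w$. We regard
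$\mathcal R=k_z\otimes_\C k_w$ and its field of fractions $\K$ as rings
of meromorphic germs in $(z,w)$. Our aim is to prove that
$X\in\mathcal R^n$.

Let $\mathfrak p$ be a minimal prime of $\mathcal R$ over $\tau$. The
fields $k_z$ and $k_w$ are unions of smooth algebras over $\C(V)$ and
$\C(\bar V)$. Hence $\mathfrak p$ lies over a prime divisor $\mathcal C$
of $V\times\bar V$ which dominates both factors, and
$\mathcal R_{\mathfrak p}$ is a discrete valuation ring with the same
uniformizer as $\mathcal C$. Let $e\geq1$ be the order of $\tau$ at
$\mathfrak p$.

\begin{lemma}\label{lem:multiple}
If $e\geq2$, then $V$ is a cone with vertex $0$ and $F\cdot F\equiv0$.
\end{lemma}

\begin{proof}
The derivative of $\tau$ along any vector field on $V\times\bar V$
vanishes on $\mathcal C$. Suppose that $V=\C b\times V_1$ with $b$ real
and $V_1\subset b^\perp$. Then $b\cdot H=0$ on $\mathcal C$. This
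equation defines an irreducible divisor projecting onto
$V_1\times\bar V_1$. Since $\tau$ vanishes on it, the component $H_1$ of
$H$ orthogonal to $b$ satisfies $H_1\cdot H_1\equiv0$. Then $H$ takes
values in $\R b$ for $w=\bar z$, which was excluded.

Thus $V$ is a cone. The two Euler fields give
$F\cdot F=-F\cdot G=G\cdot G$ on $\mathcal C$. If $F\cdot F\not\equiv0$,
then $G\cdot G$ does not vanish on $\mathcal C$, and so $\mathcal C$ is
not invariant under scaling of $F$. The function
$(F\cdot G)^2-(F\cdot F)(G\cdot G)$ is homogeneous in $F$ and vanishes on
$\mathcal C$, so it vanishes identically. Hence $|F\cdot F|=|F|^2$. The
holomorphic map $[F]$ then takes values in $\R P^{n-1}$ and is constant.
Again $H$ takes values in a fixed line.
\end{proof}

We study~\eqref{eq:flat} formally at $\mathfrak p$. A nonzero ideal of
$\mathcal R$ stable under $\partial_w$ contains a nonzero element of
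$k_z$, as one sees by normalizing and differentiating a tensor of minimal
length. Thus $\mathfrak p$ is not stable under $\partial_w$, and
likewise not under $\partial_z$. Taylor expansion in $w$ identifies the
completion of $\mathcal R_{\mathfrak p}$ with $\Bbbk[[t]]$, where $\Bbbk$
is the residue field, in such a way that
\[
 \partial_w=\partial_t,\qquad \partial_z=\partial-a\,\partial_t.
\]
Here $\partial$ is a derivation of $\Bbbk$, acting on coefficients, and
$a\in\Bbbk\setminus\{0\}$. Nonzero elements of $k_z$ and $k_w$ are units.
We replace $\Bbbk$ by any algebraically closed differential extension.

Let $\mathcal L$ be the differential domain of finite sums of expressions
\[
 \exp(\vartheta)\,t^\alpha S,\qquad
 \vartheta\in t^{-1/r}\Bbbk[t^{-1/r}],\quad \alpha\in\Bbbk,\quad
 S\in\Bbbk[\log t]((t^{1/r})),\quad r\geq1,
\]
and let $\T$ be its field of fractions. By the Hukuhara--Turrittin
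theorem, every linear differential system in $t$ over $\Bbbk((t))$ has a
fundamental matrix over $\mathcal L$~\cite[Chapter~3]{PS2003}.

The exponents $(\vartheta,\alpha)$ form a vector space over $\Q$ which
contains $\Q$. Choose a total ordering of this group in which $\Q$, with
its usual ordering, is convex. The \emph{order} of an element is its
least exponent. In a leading term we also retain the highest power of
$\log t$. On a nonconstant monomial, $\partial_t$ lowers the order by one
if $\vartheta=0$, and by more than one otherwise. In both cases
$\partial$ lowers it by at least one less. We record two consequences.
First, an element of $\T$ with nonconstant leading monomial is killed by
neither $\partial_w$ nor $\partial_z$. Subtracting a constant with the
same residue, we see that $\ker\partial_w=\Bbbk$ and
$\ker\partial_z\subset\Bbbk[[t]]$. Second, termwise integration and a
Neumann series give linear right inverses of $\partial_w$ and
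$\partial_z$ on $\mathcal L$ which preserve $\Bbbk[[t]]$. They raise the
order of a monomial by one if $\vartheta=0$, and by more than one
otherwise. Their leading terms differ by the factor $-1/a$.

\begin{lemma}\label{lem:formal}
If $X,Y\in\mathcal L^n$ satisfy~\eqref{eq:flat}, with the given $H$, then
$X\in\Bbbk[[t]]^n$.
\end{lemma}

\begin{proof}
It suffices to show that $\lambda\in\Bbbk[[t]]$. Let $\mu_k$ and $\nu_k$
be the $k$-fold primitives of $\lambda$ in $w$ and in $z$. Integration by
parts gives $X=\mu_1H+W$ and $Y=\nu_1H+\widetilde W$, where
\[
 W=A+\sum_{k\geq1}(-1)^k\mu_{k+1}G^{(k)},\qquad
 \widetilde W=\widetilde A+\sum_{l\geq1}(-1)^l\nu_{l+1}F^{(l)},
\]
and $A,\widetilde A\in\Bbbk[[t]]^n$. By~\eqref{eq:flat},
$\lambda=W\cdot\widetilde W-\mu_1\nu_1\tau$. Therefore
\begin{equation}\label{eq:quadratic}
 \lambda=-\mu_1\nu_1\tau+\frac12\sum_{k,l\geq1}(-1)^{k+l}
 \mu_{k+1}\nu_{l+1}\,\partial_w^k\partial_z^l\tau
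 +A\cdot\widetilde W+\widetilde A\cdot W-A\cdot\widetilde A.
\end{equation}
For $k\geq1$ we have $G^{(k)}\cdot H=\frac12\partial_w^k\tau+q_k$, where
\[
 q_k=-\frac12\sum_{0<j<k}\binom kjG^{(j)}\cdot G^{(k-j)}\in k_w.
\]
Hence $X\cdot H=0$ becomes, for a suitable primitive of $\lambda\tau$,
\begin{equation}\label{eq:volterra}
 \frac12\Bigl(\mu_1\tau+\int\lambda\tau\,\mathrm dw\Bigr)
 +\sum_{k\geq2}(-1)^k\mu_{k+1}q_k=-A\cdot H.
\end{equation}

Suppose that $\lambda\neq0$, and let $\beta$ be its order. If $\lambda$
contains an exponent outside $\Q$, choose the ordering so that $\beta$ is
less than every rational number. In this case the quadratic terms
in~\eqref{eq:quadratic} must cancel at their leading order. If
$\vartheta\neq0$ in $\beta$, this is impossible, since $\mu_1\nu_1\tau$
has smaller order than all the other terms. Thus $\beta\in\Bbbk$, and
cancellation means that
\[
 \frac1{(\beta+1)^2}=\frac12
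 \sum_{\substack{k,l\geq1\\k+l\leq e}}
 \frac{(-1)^{k+l}\,e!}{(e-k-l)!\,(\beta+1)_{k+1}(\beta+1)_{l+1}},
\]
where $(\cdot)_k$ is the rising factorial. As rational functions of
$\beta$, the two sides have different orders at infinity. Hence $\beta$
is an algebraic number. In every case, therefore, $\beta\in\C$.

Suppose that $\beta\leq-2-e$ in the chosen ordering. The first term
of~\eqref{eq:volterra} has order exactly $\beta+e+1<0$, because
\[
 \frac1{\beta+1}+\frac1{\beta+e+1}\neq0.
\]
If $q_k\neq0$, the $k$th term of the sum has order $\beta+k+1$. Hence the
first nonzero $q_k$ is $q_e$. In particular, $e\geq2$, and comparison of
leading terms gives $q_e-c\,\partial_w^e\tau\in\mathfrak p$ for some
$c\in\C$. By Lemma~\ref{lem:multiple}, $V$ is a cone and
$\tau=2F\cdot G$. The prime $\mathfrak p\cap(\C[V]\otimes k_w)$ is
minimal over the homogeneous element $\tau$, so it is homogeneous. Since
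$q_e$ has degree zero and $\partial_w^e\tau$ has degree one, this prime
contains the unit $q_e$, a contradiction.

Thus all exponents of $\lambda$ are rational and greater than $-2-e$.
Write $\lambda=\lambda_0+\lambda_1$, where $\lambda_0$ collects the
monomials $1,t,t^2,\ldots$, and suppose that $\lambda_1\neq0$ has order
$\beta_1$. On the right-hand side of~\eqref{eq:quadratic}, the terms not
involving $\lambda_1$ belong to $\Bbbk[[t]]$. The others have order at
least
\[
 \min\{\beta_1+2,\ 2\beta_1+2+e\}>\beta_1.
\]
They cannot produce the leading term of $\lambda_1$. Hence
$\lambda_1=0$.
\end{proof}

We return to the actual solution. Let $\mathcal N$ be the $\K$-span of
the components of $X$. By~\eqref{eq:linear}, it is stable under
$\partial_w$. Fix a basis of $\mathcal N$.

\begin{lemma}\label{lem:poles}
The coordinates of the components of $\partial_w^kX$ in this basis have
poles at $\mathfrak p$ of order bounded independently of $k$.
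\end{lemma}

\begin{proof}
Let $\Psi$ be a fundamental matrix over $\mathcal L$ of the linear system
in~\eqref{eq:linear}. Let the columns of $\Psi_0$ form a basis of its
solutions in $\Bbbk[[t]]^n$, and let $\Pi$ be a left inverse of $\Psi_0$
over $\Bbbk((t))$. Denote by $\mathbb M$ the field of meromorphic germs
in $(z,w)$. We claim that
\begin{equation}\label{eq:regular}
 \partial_w^kX=(\partial_w^k\Psi_0)\,\Pi X
 \qquad\text{in }(\mathbb M\otimes_\K\T)^n.
\end{equation}
Since $\partial_w^k\Psi_0$ has no pole, comparison of coordinates then
proves the lemma.

In characteristic zero, $\mathbb M\otimes_\K\T$ is reduced and its
minimal primes are differential ideals. It suffices to prove the claim in
the residue field $\Omega$ of one of them. We use the standard fact that
a differential field and the constants of an extension are linearly
disjoint over the constants of the field.

In $\Omega$, the vector $\Psi^{-1}X$ is killed by $\partial_w$. Its
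components and their $z$-derivatives generate a field $\Bbbk'$ of
$\partial_w$-constants over $\Bbbk$. Let $\mathcal L'$ and $\T'$ be
constructed from the algebraic closure of $\Bbbk'$. By linear
disjointness, $\T\Bbbk'$ embeds in $\T'$ as a differential field, and we
may regard $X$ as an element of $\mathcal L'^n$. Let
$Y_0\in\mathcal L'^n$ be a $z$-primitive of $\lambda H$. In a common
differential extension of $\Omega$ and $\T'$, the vector $Y-Y_0$ is
killed by $\partial_z$. The equations $X\cdot Y=\lambda$ and $H\cdot Y=0$
are affine equations for this vector, with coefficients in $\T'$. By
linear disjointness again, they have a solution whose components are
$\partial_z$-constants of $\T'$. Thus $X$ is part of a solution
of~\eqref{eq:flat} over $\mathcal L'$, and it is a power series by
Lemma~\ref{lem:formal}. This condition is a system of linear equations
over $\Bbbk$ for $\Psi^{-1}X$. Hence $X$ is a combination of the columns
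of $\Psi_0$ with coefficients in $\Bbbk'$, which
gives~\eqref{eq:regular}.
\end{proof}

\begin{lemma}\label{lem:rank}
The components of $X$ belong to $\mathcal R$.
\end{lemma}

\begin{proof}
Call $\zeta\in V$ exceptional if $(\zeta+G)\cdot(\zeta+G)\equiv0$.
By~\eqref{eq:span}, there is at most one exceptional point. Suppose first
that there is one and that $\dim V=1$. Then Lemma~\ref{lem:cone} gives
$F=g(z)b$ with $b\cdot b=0$. By~\eqref{eq:linear}, the function
$\bar g^{1/2}\,\bar b\cdot X$ is independent of $w$. Thus $\lambda$ is
the product of a function of $z$ and a function of $w$, and integration
of $X_w=\lambda H$ proves the lemma in this case.

Otherwise, choose a smooth complex projective variety $\mathcal M$ with
$\C(V)\subset\C(\mathcal M)\subset k_z$, and with a morphism $\pi$ onto
the projective closure of $V$. We take $\C(\mathcal M)$ so large that the
coordinates of $X$, and those of the $w$-derivatives of our basis, are
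rational functions on the base change $\mathcal M_{k_w}$. Consider a
prime divisor of $\mathcal M_{k_w}$ which is not mapped to the
exceptional point, and let $v$ be its valuation. For a vector, $v$
denotes the minimum over the components. The local ring is stable under
$\partial_w$.

Suppose that the divisor is defined over $\C$. If $v(F)\geq0$, then
$v(\tau)=0$. If $v(F)<0$, then~\eqref{eq:span} gives
$v(\tau)\leq v(\tau_w)=v(F)$. In both cases the matrix of the
system~\eqref{eq:linear} is regular, so the module generated by the
components of $X$ over the local ring is stable under $\partial_w$. If
the divisor is not defined over $\C$, the same holds unless it is one of
the finitely many components of $\{\tau=0\}$. To these,
Lemma~\ref{lem:poles} applies.

Consequently, the components of all the $\partial_w^kX$ are sections of
one reflexive coherent sheaf on $\mathcal M_{k_w}$, away from the fibre
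over the exceptional point. Such sections form a finite dimensional space
over $k_w$. This is clear if there is no exceptional point. If there is
one, then $m=\dim V\geq2$. Push the sheaf forward by $\pi$ and by a
finite map onto $\mathbb P^m$. The result is coherent and torsion free,
and its sections outside a point extend to global sections of its double
dual.

It follows that each component of $X$ satisfies a linear differential
equation in $w$ with coefficients in $k_w$. Its Taylor coefficients in
$z$ satisfy the same equation, and so they span a finite dimensional
space over $\C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:euclid}]
Suppose that a proper solution exists, and choose it as above. By
Lemma~\ref{lem:rank} and conjugation, $X$, $Y$ and $\lambda$ have
components in $\mathcal R$. Since $F$ is nonconstant, the extension
theorem for places gives a valuation $v$ of $k_z$, trivial on $\C$ and
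with residue field $\C$, such that $h=v(F)<0$. Let $\bar v$ be the
conjugate valuation of $k_w$. Every nonzero element of $\mathcal R$ can
be written as $\sum a_r\otimes b_r$, with $b_r\neq0$ and with distinct
values $v(a_r)$. The formulas
\[
 v_1=\min_rv(a_r),\qquad
 v_2=\min_r\bigl(v(a_r)+\bar v(b_r)\bigr)
\]
define valuations on $\mathcal R$.

We first show that $v_2(\lambda)=2v_2(X)$. Each homogeneous piece of the
graded ring of $v$ is spanned by one element $\eta_\alpha$. Put
$s=v_2(X)$, and write the leading part of $X$ as
$\sum_\alpha c_\alpha\,\eta_\alpha\otimes\bar\eta_{s-\alpha}$ with
$c_\alpha\in\C^n$. The leading part of $Y$ is
$\sum_\alpha\bar c_\alpha\,\eta_{s-\alpha}\otimes\bar\eta_\alpha$. The
component of bidegree $(s,s)$ of their product is
\[
 \sum_\alpha|c_\alpha|^2\,(\eta_\alpha\eta_{s-\alpha})\otimes
 \overline{(\eta_\alpha\eta_{s-\alpha})},
\]
which is a positive multiple of $\eta_s\otimes\bar\eta_s$. This proves
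the assertion.

Since $\lambda$ is real, it belongs to $S\otimes\bar S$, where $S$ is the
smallest subspace of $k_z$ with $\lambda\in S\otimes k_w$. Thus
$v_2(\lambda)\geq2v_1(\lambda)$, and so $v_2(X)\geq v_1(\lambda)$. Let
$y\in k_w^n$, $\lambda_0\in k_w$ and $b\in E$ be the leading coefficients
of $X$, $\lambda$ and $F$ for $v_1$. The equation $X_w=\lambda H$ gives
$v_1(X)\leq v_1(\lambda)+h$. Therefore
\begin{equation}\label{eq:leading}
 \bar v(y)\geq v_2(X)-v_1(X)\geq-h>0.
\end{equation}
In particular, $y$ is not constant. Hence $v_1(X)=v_1(\lambda)+h$ and,
with compatible normalizations, $y'=\lambda_0b$. A linear form which
kills $b$ is constant on $y$, and this constant is zero
by~\eqref{eq:leading}. Thus
\[
 y=\mu b,\qquad \mu'=\lambda_0,\qquad \bar v(\mu)\geq-h.
\]

The first equation in~\eqref{eq:linear} now gives $v_1(\tau)\geq h$. The
coefficient of $\tau$ at the value $h$ is $\tau_0=c+2b\cdot G$ for some
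$c\in\C$, and it is nonzero by~\eqref{eq:span}. The same equation gives
$\mu'\tau_0=-\mu\tau_0'/2$. Hence $\mu^2\tau_0$ is a nonzero constant.
However,
\[
 \bar v(\mu^2\tau_0)\geq-2h+h>0,
\]
which is a contradiction.
\end{proof}

\section{Minimality and the mean curvature estimate}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Let $\mathcal S$ be the family of all proper solutions in $N$. It is
stable, and it contains the germ of any biharmonic surface at any point
where $H\neq0$. Suppose that $|H(0)|$ is unbounded on $\mathcal S$ while
$\varphi(0)$ stays in a compact set. Then $\mathcal S$ contains a
sequence for which $\varphi(0)$ converges and $|H(0)|\to\infty$.
Propositions~\ref{prop:active} and~\ref{prop:limit} give a proper
solution in $\R^n$, contrary to Proposition~\ref{prop:euclid}. This
proves~(i). It also verifies the hypothesis of
Proposition~\ref{prop:maximum}, which gives~(ii).
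\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:bound}(ii) with $\kappa=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
Theorem~\ref{thm:bound}(ii) gives $\tau\leq1$.
By~\eqref{eq:subharmonic}, we have $(1-\tau)_{zw}\leq2\lambda(1-\tau)$.
If $\tau=1$ at one point, the strong maximum principle gives
$\tau\equiv1$. Then~\eqref{eq:subharmonic} yields $|D_zH|^2=\lambda$.
Since $\ip Y{D_zH}=-\lambda$, it follows that $D_zH=-X$. As $H$ is normal
to the surface, $D_zH=H_z$ in $\R^{n+1}$, and so $c=\varphi+H$ is a
constant vector. We have $|c|^2=2$ and $\varphi\cdot c=1$. Thus the
surface lies in a hypersphere of radius $1/\sqrt2$. The vector
$H=c-\varphi$ is normal to this hypersphere, so the surface is minimal in
it.
\end{proof}

\end{document}
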